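\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hmargin=3.0cm,vmargin=3.0cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}

\newcommand{\dfn}{\doteq}
\newcommand{\st}{\ ; \ }
\newcommand{\lra}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{\mathsf{Re}}}
\renewcommand{\Im}{\operatorname{\mathsf{Im}}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\D}{\mathscr{D}}
\newcommand{\CC}{\mathscr{C}}
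\newcommand{\cinfty}{\mathscr{C}^\infty}
\newcommand{\sob}{\mathscr{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\ensuremath{(\mathrm{P})}}

\title[Top-degree solvability]{Top-degree solvability and cohomology of locally integrable structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We characterize local solvability in top degree for the differential complex of an arbitrary smooth locally integrable structure. Whatever the rank and the corank, it holds, for smooth forms or equivalently for currents, if and only if no solution of the structure has a peak. Cordaro and Hounie proved that this condition is necessary (1990), and that it is sufficient in corank one (1999). The proof rests on a stable form of the maximum principle, applied to Gaussian regularizations that take the place of partial Fourier series. The same tools yield a propagation theorem for singularities, as well as global solvability and finiteness theorems on compact manifolds. For a closed CR submanifold of $\C^N$ of any codimension, we show that the top cohomology vanishes if no Levi form is definite, and is infinite dimensional otherwise.
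\end{abstract}

\maketitle

\section{Introduction}

This paper is about the last equation in the differential complex of a locally integrable structure. For tube structures, Ara\'ujo, Ferra, Jahnke and Ragognette~\cite{afjr} used partial Fourier series to relate solvability, a weak form of hypoellipticity and finiteness of the cohomology. A general structure carries no group action, hence no such series. We replace them by a decomposition into scales that still commutes with the complex, and we control each scale by the maximum principle.

Let $\Omega$ be a smooth manifold of dimension $m + n$, with $m, n \geq 1$, and let $\VV \subset \C T \Omega$ be a smooth subbundle of rank $n$. A \emph{solution} is a function annihilated by the sections of $\VV$. We always assume that $\VV$ is \emph{locally integrable}: its orthogonal $T' \subset \C T^* \Omega$ is locally spanned by the differentials of $m$ smooth solutions. With $\Lambda^q \dfn \bigwedge^q \VV^*$, the exterior derivative induces a complex~\cite{treves, bch}
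\begin{equation*}
  \dd' : \cinfty(\Omega; \Lambda^{q}) \lra \cinfty(\Omega; \Lambda^{q + 1}),
  \quad q \in \{0, \ldots, n - 1\},
\end{equation*}
whose cohomology spaces are denoted by $H^q_{\dd'}(\cinfty(\Omega))$. Tube complexes and the tangential Cauchy--Riemann complexes of CR submanifolds are special cases. In a suitable local frame $L_1, \ldots, L_n$ of $\VV$, the equation $\dd' u = f$ in top degree reads
\begin{equation}
  \label{eq:main}
  L_1 u_1 + \cdots + L_n u_n = f.
\end{equation}

For $n = 1$, local solvability of~\eqref{eq:main} is decided by the condition of Nirenberg and Treves~\cite{nt63}. Cordaro and Hounie~\cite{ch90} proposed an extension of that condition to every $n$, which we call~\PP: near the point considered, the real part of a solution never has a compact set of local maxima (Definition~\ref{def:peak}). They proved that it is necessary in any corank $m$, and that it is sufficient when $m = 1$, first for real-analytic structures~\cite{ch90} and then for smooth ones~\cite{ch99}. The other degrees in corank one are studied in~\cite{ct97, ch01}, and the problem for hyperfunctions in~\cite{ctr98}. To our knowledge, sufficiency has remained open for $m, n \geq 2$, even for real-analytic structures. The main result below (Theorem~\ref{thm:main}) settles it: for every smooth locally integrable structure,
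\begin{equation*}
  \PP
  \iff \text{\eqref{eq:main} is locally solvable in $\cinfty$}
  \iff \text{\eqref{eq:main} is locally solvable in $\D'$}.
\end{equation*}

The key step is Theorem~\ref{thm:stable}. It says that the qualitative condition~\PP\ implies a maximum principle for approximate solutions at scale $\delta$, with an error constant $O(\delta^{-n-1})$. We apply it to the approximations of Baouendi and Treves~\cite{bt81}. That polynomial bounds on shrinking neighborhoods lead to smooth solutions is an idea familiar from Dufresnoy's work on $\bar\del$~\cite{duf79}.

In Sections~\ref{sec:propagation} and~\ref{sec:finiteness} we turn to global questions. We prove a minimum principle for the regularity of a distribution (Theorem~\ref{thm:minimum}), in the spirit of H\"ormander's results for a single operator~\cite{hor78}. It shows that~\PP\ is also equivalent to a weak form of hypoellipticity (Corollary~\ref{cor:hypo}). Under a nontrapping hypothesis, it gives closed range in the first and last degrees and finiteness of the top cohomology on compact manifolds (Corollary~\ref{cor:compact}). Unlike the global results in~\cite{afjr, ckmt26, advn26}, these do not require the structure to be defined by global closed $1$-forms.

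For CR structures, \PP\ means that no Levi form is definite. The Poincar\'e Lemma in top degree was known to fail at points where some Levi form is definite~\cite{afn81}, and to hold at points where all of them are indefinite~\cite{nac84}; Corollary~\ref{cor:cr_local} decides all the degenerate cases. Finally, Theorem~\ref{thm:cr_global} characterizes the closed CR submanifolds of $\C^N$ whose top cohomology vanishes. The vanishing theorems of Malgrange type in~\cite{ll00, bh10} need no global embedding, but assume stronger concavity or bracket conditions.

We do not treat intermediate degrees, nor involutive structures that fail to be locally integrable.

\section{Preliminaries}

\subsection{Standard charts and peak solutions}

By a \emph{standard chart} we mean an open set $U \subset \Omega$, identified through coordinates $(x,t)$ with a bounded open subset of $\R^m \times \R^n$, together with a map $\Phi \in \cinfty_c(\R^{m + n}; \R^m)$ such that $\| \Phi_x \| \leq 1/2$ everywhere and the components of
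\begin{equation*}
  Z(x,t) \dfn x + i \Phi(x,t)
\end{equation*}
are solutions in $U$. Every point lies in a standard chart. Indeed, by~\cite[Section~I.10]{bch} there are coordinates centered at the point, and solutions of this form near it, with $\Phi(0,0) = 0$ and $\Phi_x(0,0) = 0$. After multiplication by a cutoff function $\chi(x/\epsilon, t/\epsilon^2)$ we have $\Phi_x = O(\epsilon)$.

Let $M_1, \ldots, M_m, L_1, \ldots, L_n$ be the frame on $\R^{m+n}$ dual to $\dd Z_1, \ldots, \dd Z_m$, $\dd t_1, \ldots, \dd t_n$. These vector fields commute, the $M_k$ involve only $x$-derivatives, and the $L_j$ span $\VV$ over $U$. Set
\begin{equation}
  \label{eq:pairing}
  \langle f, v \rangle \dfn \int f v J \, \dd x \, \dd t,
  \quad J \dfn \det Z_x.
\end{equation}
By Stokes' Theorem, the transposes of $M_k$ and $L_j$ for this pairing are $-M_k$ and $-L_j$. As in~\cite[Chapter~II]{treves}, we use the operators
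\begin{equation*}
  \Delta \dfn M_1^2 + \cdots + M_m^2,
  \quad
  \Box \dfn L_1^2 + \cdots + L_n^2.
\end{equation*}
Write $[w]^2 \dfn w_1^2 + \cdots + w_m^2$ for $w \in \C^m$, and let $(\xi, \tau)$ be the variables dual to $(x,t)$. If $i \zeta_k$ is the symbol of $M_k$ then $\xi = (I + i \, {}^{\mathrm{t}} \Phi_x) \zeta$ is real, so $|\Im \zeta| \leq |\Re \zeta|/2$ and $\Re [\zeta]^2 \geq c |\xi|^2$ with $c > 0$. Hence $\Delta$ is microlocally elliptic on $\{\xi \neq 0\}$. The principal symbol of $-\Box$ has real part at least $|\tau|^2/2 - C|\xi|^2$. Hence $\Box$ is microlocally elliptic on $\{\xi = 0\}$, and $\Box + \kappa \Delta$ is elliptic for large $\kappa > 0$.

\begin{Def}
  \label{def:peak}
  Let $h$ be a smooth solution in an open set $V \subset \Omega$. We say that $h$ \emph{peaks on} a set $E \subset \Omega$ if $\Re h \leq 0$ on $E \cap V$ and the \emph{peak set} $E \cap \{ \Re h = 0 \}$ is compact and non-empty. When $E = \Omega$ we call $h$ a \emph{peak solution}.

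  The structure $\VV$ satisfies \emph{condition~\PP\ at $p$} if some neighborhood of $p$ contains the domain of no peak solution.
\end{Def}

This is condition $(\mathrm{P}_{n-1})$ of~\cite{ch90}. Only the following formally weaker property will be used to solve equations.

\begin{Def}
  A standard chart $U$ is \emph{admissible} if there is no peak solution of the form $Q(Z)|_V$, with $V \subset U$ open and $Q$ a holomorphic polynomial of degree at most $2$.
\end{Def}

Admissibility is preserved if we shrink $U$ or translate the coordinates.

\subsection{Gaussian regularization}

Fix a standard chart. Throughout the paper $0 < \delta \leq 1$, and constants do not depend on $\delta$. If $F(z,t)$ is a function on $\C^m \times \R^n$ we write $F^\flat(x,t) \dfn F(Z(x,t),t)$. When $F$ is $\CC^1$ and holomorphic in $z$,
\begin{equation*}
  M_k F^\flat = (\del_{z_k} F)^\flat,
  \quad
  L_j F^\flat = (\del_{t_j} F)^\flat.
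\end{equation*}
Let $g_\delta(w) \dfn (4 \pi \delta^2)^{-m/2} e^{-[w]^2/4\delta^2}$. For $v$ continuous and of polynomial growth on $\R^{m+n}$ we define, following~\cite{bt81},
\begin{equation*}
  G_\delta v(z,t) \dfn \int_{\R^m} g_\delta(z - Z(y,t)) \, v(y,t) J(y,t) \, \dd y,
  \quad
  A_\delta v \dfn (G_\delta v)^\flat.
\end{equation*}
The function $G_\delta v$ is entire in $z$. We will estimate it on the thickenings
\begin{equation*}
  K(\delta) \dfn \{ (z,t) \st |z - Z(x',t')| \leq \delta, \ |t - t'| \leq \delta \text{ for some } (x',t') \in K \}
\end{equation*}
of sets $K \subset \R^{m+n}$.

\begin{Lem}
  \label{lem:kernel}
  Given $C_0 > 0$ and $\alpha \in \Z_+^m$, there is $C > 0$ such that
  \begin{equation}
    \label{eq:kernel}
    | (\del^\alpha g_\delta)(z - Z(y,t)) | \leq C \delta^{-m - |\alpha|} e^{-|x - y|^2 / 64 \delta^2}
  \end{equation}
  whenever $|z - Z(x,t)| \leq \max \{ C_0 \delta, |x - y|/4 \}$. In particular, \eqref{eq:kernel} holds for all $y$ if $(z,t) \in K(\delta)$ and $x = \Re z$, with $C$ independent of $K$.
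\end{Lem}
\begin{proof}
  Put $w \dfn Z(x,t) - Z(y,t)$, $w' \dfn z - Z(x,t)$ and $d \dfn |x - y|$. Since $\|\Phi_x\| \leq 1/2$, we have $\Re [w]^2 \geq 3d^2/4$ and $|w| \leq \sqrt{5}\, d/2$. Therefore
  \begin{equation*}
    \Re [w + w']^2
    \geq \tfrac{3}{4} d^2 - \sqrt{5} \, d |w'| - |w'|^2
    \geq \tfrac{1}{2} d^2 - 6 |w'|^2
    \geq \tfrac{1}{8} d^2 - 6 C_0^2 \delta^2.
  \end{equation*}
  Moreover, $\delta^{|\alpha|} \del^\alpha g_\delta / g_\delta$, evaluated at $w + w'$, is a polynomial in $(w + w')/\delta = O(1 + d/\delta)$. This proves~\eqref{eq:kernel}. The last claim holds because $Z$ is Lipschitz.
\end{proof}

\begin{Lem}
  \label{lem:gauss}
  The following properties hold.
  \begin{enumerate}
  \item If $v$ and $L_j v$ are continuous and of polynomial growth, then $\del_{t_j} G_\delta v = G_\delta L_j v$. Likewise, $\del_{z_k} G_\delta v = G_\delta M_k v$.
  \item The operators $A_\delta$ are symmetric for~\eqref{eq:pairing} and uniformly bounded on $L^1$ and $L^\infty$. They preserve the Schwartz class, on which they commute with $M_k$ and $L_j$.
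  \item If $v$ is bounded and continuous, then $A_\delta v \to v$ pointwise as $\delta \to 0$, and $\del_\epsilon A_{\sqrt{\epsilon}} v = \Delta A_{\sqrt{\epsilon}} v$. For $k \geq 1$ we have
    \begin{equation}
      \label{eq:taylor}
      v = \sum_{l = 0}^{k - 1} \frac{(-1)^l}{l!} \Delta^l A_1 v
      + \frac{2 (-1)^k}{(k - 1)!} \int_0^1 \delta^{2k} \Delta^k A_\delta v \, \frac{\dd \delta}{\delta}
    \end{equation}
    at every point where the integral converges absolutely.
  \end{enumerate}
\end{Lem}
\begin{proof}
  (1) Fix $z$ and $\phi \in \cinfty_c(\R^n)$. Then
  \begin{equation*}
    \int G_\delta v(z,t) \phi(t) \, \dd t = \langle v, \phi \, g_\delta(z - Z) \rangle.
  \end{equation*}
  The fields $L_j$ and $M_k$ map $\phi \, g_\delta(z - Z)$ to $(\del_{t_j} \phi) g_\delta(z - Z)$ and $-\phi \, (\del_k g_\delta)(z - Z)$, respectively. Transposition gives both identities in the sense of distributions in $t$, hence everywhere by continuity.

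  (2) This follows from~(1), from~\eqref{eq:kernel} and from the fact that $g_\delta$ is even.

  (3) Substitute $y = x + \delta y'$. By dominated convergence, $A_\delta v(x,t)$ tends to $v(x,t)$ times the Gaussian integral $J(x,t) \int g_1(Z_x(x,t) y') \, \dd y' = 1$. The derivative in $\epsilon$ is given by the heat equation for $g_{\sqrt{\epsilon}}$. Finally, \eqref{eq:taylor} is Taylor's formula for $\epsilon \mapsto A_{\sqrt{\epsilon}} v$, centered at $1$, in the limit $\epsilon \to 0$.
\end{proof}

The next expansion is our substitute for a partial Fourier series. Let $\delta_\nu \dfn 2^{-\nu}$, $\nu \in \Z_+$. We call a sequence \emph{rapidly decreasing} if it is $O(\delta_\nu^k)$ for every $k$.

\begin{Prop}
  \label{prop:series}
  For each $f \in \cinfty_c(\R^{m+n})$ there are Schwartz functions $f_\nu$, with $\| f_\nu \|_{L^1}$ rapidly decreasing, such that $f = \sum_{\nu} A_{\delta_\nu} f_\nu$ in $L^1$.
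\end{Prop}
\begin{proof}
  Set $f_0 \dfn f$ and $f_{\nu + 1} \dfn f_\nu - A_{\delta_\nu} f_\nu$. The series telescopes, so it suffices to estimate $f_\nu$. For a Schwartz function $v$, Lemma~\ref{lem:gauss} gives $v - A_\delta v = - \int_0^{\delta^2} A_{\sqrt{\epsilon}} \Delta v \, \dd \epsilon$. Hence there is $C_1 > 0$ such that
  \begin{equation*}
    \| v - A_\delta v \|_{L^1} \leq C_1 \| v \|_{L^1},
    \quad
    \| v - A_\delta v \|_{L^1} \leq C_1 \delta^2 \| \Delta v \|_{L^1}.
  \end{equation*}
  Recall that $\Delta$ commutes with $A_\delta$. Using the second bound in the last $k$ steps of the recursion, and the first one in the other steps, we get
  \begin{equation*}
    \| f_\nu \|_{L^1} \leq C_1^\nu \, \delta_{\nu - k}^{2k} \, \| \Delta^k f \|_{L^1},
    \quad \nu \geq k.
  \end{equation*}
  Since $k$ is arbitrary and $C_1$ does not depend on it, the claim follows.
\end{proof}

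\section{A stable maximum principle}

In this section we show that the maximum principle survives, with polynomial loss, for functions that are only approximately solutions. No information on the fibers of $Z$ is available, so we work with unions of $\delta$-balls instead.

\begin{Thm}
  \label{thm:stable}
  Let $U$ be an admissible chart and $V \Subset U$ a non-empty open set. There is $C > 0$ such that
  \begin{equation}
    \label{eq:stable}
    \max_{\overline{V}} |F^\flat|
    \leq
    \max_{\del V} |F^\flat| + C \delta^{-n - 1} \max_{\overline{V}(\delta)} |\nabla_t F|
  \end{equation}
  for every $\delta \in (0,1]$ and every $F \in \CC^1(\C^m \times \R^n)$ which is holomorphic in $z$.
\end{Thm}
\begin{proof}
  Let $\eta \dfn \max_{\overline{V}(\delta)} |\nabla_t F|$. We approximate $F^\flat$ by a function that is locally a smooth, almost holomorphic function of $Z$ alone.

  \emph{Step 1: freezing the variable $t$.}
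  By rescaling a periodic partition of unity, we obtain a smooth, locally finite partition of unity $\{ \chi_a \}$ on $\C^m$ with the following properties. The supports $S_a$ have diameter at most $\delta/2$, each point lies in at most $C$ of them, and the derivatives of $\chi_a$ of order $l \leq 2$ are bounded by $C \delta^{-l}$. Let
  \begin{equation*}
    T_a \dfn \{ t \in \R^n \st (x,t) \in \overline{V} \text{ and } Z(x,t) \in S_a \text{ for some } x \}.
  \end{equation*}
  Choose a maximal subset of $T_a$ whose points have mutual distances $\geq \delta$, and let $O_a$ be the union of the open balls of radius $\delta$ centered at these points. Then $T_a \subset O_a$, and there are at most $C \delta^{-n}$ balls because $V$ is bounded. Moreover,
  \begin{equation}
    \label{eq:inside}
    \operatorname{dist}(z, S_a) \leq \delta/2, \ t \in O_a
    \Longrightarrow
    (z,t) \in \overline{V}(\delta).
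  \end{equation}

  Select a point in each connected component of $O_a$, and let $\pi_a(t)$ be the point selected in the component of $t$. The map $\pi_a$ is locally constant on $O_a$. The points $t$ and $\pi_a(t)$ are connected by a chain of distinct balls, hence by a polygonal path in $O_a$ of length at most $C \delta^{1 - n}$. By~\eqref{eq:inside},
  \begin{equation}
    \label{eq:oscillation}
    | F(z, \pi_a(t)) - F(z,t) | \leq C \delta^{1 - n} \eta
    \quad \text{if } \operatorname{dist}(z, S_a) \leq \delta/2, \ t \in O_a.
  \end{equation}

  For $p = (x,t) \in \overline{V}$ let $I(p) \dfn \{ a \st Z(p) \in S_a \}$. If $a \in I(p)$ then $t \in T_a$, so we may define a smooth function on $\C^m$ by
  \begin{equation*}
    F_p(z) \dfn \sum_{a \in I(p)} \chi_a(z) F(z, \pi_a(t)).
  \end{equation*}
  These functions have two properties.
  \begin{enumerate}
  \item[(i)] If $p' \in \overline{V}$ is close enough to $p$, then $F_{p'}(Z(p')) = F_p(Z(p'))$. If in addition $Z(p') = Z(p)$, then $F_{p'} = F_p$.
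  \item[(ii)] At the point $Z(p)$, the function $F_p - F(\cdot, t)$ and its real derivatives of order at most $2$ are bounded by $C \delta^{-n - 1} \eta$.
  \end{enumerate}
  To prove (i), note that the sets $S_a$ are closed and locally finite. Thus for $p' = (x',t')$ near $p$ we have $I(p') \subset I(p)$, and $\pi_a(t') = \pi_a(t)$ for all $a \in I(p)$. The indices in $I(p) \setminus I(p')$ contribute nothing at $Z(p')$, and there are no such indices if $Z(p') = Z(p)$. To prove (ii), write
  \begin{equation*}
    F_p(z) - F(z,t) = \sum_{a \in I(p)} \chi_a(z) \big( F(z, \pi_a(t)) - F(z,t) \big)
  \end{equation*}
  for $z$ near $Z(p)$, and use~\eqref{eq:oscillation} and Cauchy's inequalities.

  \emph{Step 2: a function whose maximum is on the boundary.}
  Since $\Re F(\cdot, t)$ is pluriharmonic, (ii) provides a constant $C_2$ with the following property. For any $b > C_2 \delta^{-n - 1} \eta$ and any $p \in \overline{V}$, we have $|F_p(Z(p)) - F^\flat(p)| \leq b$, and the complex Hessian of
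  \begin{equation*}
    \psi_p(z) \dfn \Re F_p(z) + b |z|^2
  \end{equation*}
  is positive definite at $Z(p)$. Define $\psi(p) \dfn \psi_p(Z(p))$. By (i), $\psi = \psi_p \circ Z$ near each $p \in \overline{V}$, so $\psi$ is continuous. We claim that its maximum over $\overline{V}$ is attained on $\del V$.

  Suppose not. Let $p_0$ be a maximum point, $z_0 \dfn Z(p_0)$ and
  \begin{equation*}
    K_0 \dfn \{ p \in \overline{V} \st Z(p) = z_0, \ F_p = F_{p_0} \}.
  \end{equation*}
  By (i), $p \mapsto F_p$ is locally constant on the compact set $\overline{V} \cap Z^{-1}(z_0)$, so $K_0$ is compact. All its points are maximum points of $\psi$, hence $K_0 \subset V$. By (i) again, $K_0$ has an open neighborhood $V_0 \subset V$ such that
  \begin{equation*}
    \psi = \psi_{p_0} \circ Z \ \text{ in } V_0,
    \quad
    V_0 \cap Z^{-1}(z_0) = K_0.
  \end{equation*}
  Taylor's formula gives $c > 0$ and a holomorphic polynomial $Q$ of degree at most $2$ (the Levi polynomial), with $Q(z_0) = 0$, such that
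  \begin{equation*}
    \psi_{p_0}(z) \geq \psi_{p_0}(z_0) + \Re Q(z) + c |z - z_0|^2
  \end{equation*}
  in an open ball $B$ centered at $z_0$. As $\psi \leq \psi_{p_0}(z_0)$, it follows that
  \begin{equation*}
    \Re Q(Z) \leq - c |Z - z_0|^2
    \quad \text{in } V_0 \cap Z^{-1}(B).
  \end{equation*}
  On this open set $Q(Z)$ is therefore a peak solution, with peak set $K_0$. This contradicts admissibility and proves the claim.

  \emph{Step 3: conclusion.}
  On $\overline{V}$ we now have
  \begin{equation*}
    \Re F^\flat
    \leq \psi + b
    \leq \max_{\del V} \psi + b
    \leq \max_{\del V} |F^\flat| + b \Big( 2 + \max_{\overline{V}} |Z|^2 \Big).
  \end{equation*}
  Let $b$ decrease to $C_2 \delta^{-n - 1} \eta$, and apply the result to $e^{i \theta} F$ for all $\theta \in \R$.
\end{proof}

\begin{Rem}
  The passage from strictly plurisubharmonic functions to quadratic polynomials in Step~2 is classical for closed subsets of $\C^m$; see~\cite{slo86}. Step~1 makes it applicable although $Z$ need not be injective and $F^\flat$ need not be constant on its fibers.
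\end{Rem}

\section{Local solvability in top degree}

\subsection{Estimates for test functions}

Let $U$ be an admissible chart containing the origin. Fix $r > 0$ such that $V \dfn \{ |x| < 2r, \ |t| < 2r \} \Subset U$. Then fix $\rho \in (0,r)$ so small that
\begin{equation}
  \label{eq:rho}
  |Z(x,t) - Z(x,t')| \leq r/4
  \quad \text{if } x \in \R^m, \ |t|, |t'| \leq \rho.
\end{equation}
We set $W \dfn \{ |x| < r, \ |t| < \rho \}$ and introduce the closed sets
\begin{equation*}
  Y \dfn \{ (Z(x,t'), t) \st |x| \geq 2r, \ |t|, |t'| \leq \rho \},
  \quad
  X_\delta \dfn \overline{V}(\delta) \cup Y.
\end{equation*}
By~\eqref{eq:rho} and Lemma~\ref{lem:kernel}, estimate~\eqref{eq:kernel} holds for $(z,t) \in X_\delta$, $x = \Re z$ and $|y| \leq r$. Hence, for $\phi \in \cinfty_c(W)$, the function $G_\delta \phi$ belongs to the space $\CC_0(X_\delta)$ of continuous functions vanishing at infinity, and
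\begin{equation}
  \label{eq:G_bound}
  \sup_{X_\delta} | G_\delta M^\alpha \phi |
  = \sup_{X_\delta} | \del_z^\alpha G_\delta \phi |
  \leq C_\alpha \delta^{-|\alpha|} \| \phi \|_{L^\infty}.
\end{equation}

\begin{Lem}
  \label{lem:scale}
  There is $C > 0$ such that
  \begin{equation*}
    \| A_\delta v \|_{L^\infty(\R^{m+n})}
    \leq C \delta^{-n - 1} \sum_{j = 1}^n \sup_{X_\delta} | G_\delta L_j v |,
    \quad \forall v \in \cinfty_c(W).
  \end{equation*}
\end{Lem}
\begin{proof}
  We have $G_\delta v(z,t) = 0$ for $|t| \geq \rho$. Let $|x| \geq 2r$ and $|t| < \rho$. Keeping $z = Z(x,t)$ fixed, we integrate $\del_{t_1} G_\delta v = G_\delta L_1 v$ along a segment parallel to the $t_1$-axis that joins the sphere of radius $\rho$ to $t$. This shows that
  \begin{equation*}
    |A_\delta v| \leq 2 \rho \sup_Y |G_\delta L_1 v|
  \end{equation*}
  outside $V$, and in particular on $\del V$. Inside $V$, apply Theorem~\ref{thm:stable} to $F = G_\delta v$.
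\end{proof}

\begin{Prop}
  \label{prop:distribution}
  For every $\ell \in \Z_+$ there is $C > 0$ such that
  \begin{equation}
    \label{eq:apriori}
    \| v \|_{\CC^\ell} \leq C \sum_{j = 1}^n \| L_j v \|_{\CC^{\ell + n + 3}},
    \quad \forall v \in \cinfty_c(W).
  \end{equation}
  Consequently, for every $f \in \mathscr{E}'(\R^{m+n})$, equation~\eqref{eq:main} has a solution in $\D'(W)$.
\end{Prop}
\begin{proof}
  Choose $k$ with $n + 2 \leq 2k \leq n + 3$. For $l \leq k$, Lemma~\ref{lem:scale} applied to $\Delta^l v$, together with~\eqref{eq:G_bound}, gives
  \begin{equation*}
    \| \Delta^l A_\delta v \|_{L^\infty} \leq C \delta^{-n - 1} \sum_{j = 1}^n \| \Delta^l L_j v \|_{L^\infty}.
  \end{equation*}
  Since $2k > n + 1$, we may insert this in~\eqref{eq:taylor} and obtain~\eqref{eq:apriori} for $\ell = 0$. The general case follows by applying this one to $M^\alpha L^\beta v$. If $f$ has order $\ell$, then $|\langle f, v \rangle|$ is bounded by a multiple of the right-hand side of~\eqref{eq:apriori}, and the Hahn--Banach Theorem provides the solution.
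\end{proof}

\subsection{Construction of smooth solutions}

\begin{Prop}
  \label{prop:smooth}
  For every $f \in \cinfty_c(\R^{m+n})$, equation~\eqref{eq:main} has a solution in $\cinfty(W)$.
\end{Prop}
\begin{proof}
  We first find a solution that is smooth in $x$. By Proposition~\ref{prop:series} and the symmetry of $A_\delta$, we have $\langle f, v \rangle = \sum_\nu \langle f_\nu, A_{\delta_\nu} v \rangle$. Thus, by Lemma~\ref{lem:scale},
  \begin{equation*}
    | \langle f, v \rangle |
    \leq \sum_{\nu, j} c_\nu \sup_{X_{\delta_\nu}} | G_{\delta_\nu} L_j v |,
    \quad \forall v \in \cinfty_c(W),
  \end{equation*}
  where $c_\nu \dfn C \delta_\nu^{-n - 1} \| f_\nu \|_{L^1}$ is rapidly decreasing. We apply the Hahn--Banach Theorem in the $\ell^1$-sum, over $\nu$ and $j$, of the spaces $\CC_0(X_{\delta_\nu})$. It yields measures $\mu_{\nu j}$ on $X_{\delta_\nu}$, of total variation at most $c_\nu$, such that
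  \begin{equation*}
    \langle f, v \rangle = \sum_{\nu, j} \int G_{\delta_\nu} L_j v \, \dd \mu_{\nu j},
    \quad \forall v \in \cinfty_c(W).
  \end{equation*}
  Define $u_j \in \D'(W)$ by
  \begin{equation*}
    \langle u_j, \phi \rangle \dfn - \sum_\nu \int G_{\delta_\nu} \phi \, \dd \mu_{\nu j}.
  \end{equation*}
  Then $\sum_j L_j u_j = f$ in $W$. By~\eqref{eq:G_bound},
  \begin{equation*}
    | \langle u_j, M^\alpha \phi \rangle | \leq C_\alpha \| \phi \|_{L^\infty} \sum_\nu c_\nu \delta_\nu^{-|\alpha|},
  \end{equation*}
  so every $M^\alpha u_j$ is a measure. In particular all the distributions $\Delta^k u_j$, $k \in \Z_+$, lie in one and the same local Sobolev space. Since $\Delta$ is microlocally elliptic on $\{ \xi \neq 0 \}$, we conclude that $\mathrm{WF}(u_j) \subset \{ \xi = 0 \}$.

  We now remove the remaining singularities. As $\Box$ is microlocally elliptic on $\{\xi = 0\}$, there is a properly supported pseudodifferential operator $R$ on $W$ such that $\Box R - I$ is smoothing in a conic neighborhood of that set. Let
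  \begin{equation*}
    w_{jk} \dfn R (L_j u_k - L_k u_j),
    \quad
    \tilde{u}_k \dfn u_k - \sum_{j = 1}^n L_j w_{jk}.
  \end{equation*}
  Since $w_{jk} = - w_{kj}$ and the $L_j$ commute, we still have $\sum_k L_k \tilde{u}_k = f$. Modulo $\cinfty(W)$,
  \begin{equation*}
    \Box \tilde{u}_k \equiv \Box u_k - \sum_{j = 1}^n L_j (L_j u_k - L_k u_j) = L_k f.
  \end{equation*}
  So $\Box \tilde{u}_k$ is smooth, while $\mathrm{WF}(\tilde{u}_k)$ is contained in $\{ \xi = 0 \}$, where $\Box$ is elliptic. Hence $\tilde{u}_k \in \cinfty(W)$.
\end{proof}

\subsection{The characterization}

\begin{Thm}
  \label{thm:main}
  Let $\VV$ be a smooth locally integrable structure of rank $n$ and arbitrary corank. For $p \in \Omega$, the following are equivalent:
  \begin{enumerate}
  \item $\VV$ satisfies condition~\PP\ at $p$;
  \item $p$ belongs to an admissible chart;
  \item Every open neighborhood $U$ of $p$ contains another one, $W$, such that for each $f \in \cinfty(U; \Lambda^n)$ there is $u \in \cinfty(W; \Lambda^{n - 1})$ with $\dd' u = f$ in $W$;
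  \item The same holds with $\D'$ in place of $\cinfty$;
  \item Among the germs at $p$ of smooth sections of $\Lambda^n$, those of the form $\dd' u$, with $u$ a germ of a distribution section, form a subspace of finite codimension.
  \end{enumerate}
\end{Thm}
\begin{proof}
  Clearly (1) implies (2), and each of (3) and (4) implies (5). If (2) holds, we may assume that the chart is centered at $p$ and contained in $U$. After multiplying $f$ by a cutoff function equal to $1$ on $W$, we obtain (3) and (4) from Propositions~\ref{prop:smooth} and~\ref{prop:distribution}.

  The implication from (5) to (1) is a slight sharpening of the necessity theorem of~\cite{ch90}, and is proved by H\"ormander's classical method. Take a standard chart centered at $p$. The subspace in (5) is stable under multiplication by $Z_1$. By the Cayley--Hamilton Theorem, there is a non-zero polynomial $q$ such that $\varphi \dfn q(Z_1)$ multiplies every smooth germ into that subspace. Since $\Re Z_1 = x_1$, the function $\varphi$ does not vanish identically on any non-empty open set.

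  Let $B_k$ be the ball of radius $1/k$ centered at the origin. The sets
  \begin{equation*}
    \Big\{ f \in \cinfty(\R^{m+n}) \st |\langle \varphi f, v \rangle| \leq k \sum_j \| L_j v \|_{\CC^k}, \ \forall v \in \cinfty_c(B_k) \Big\},
    \quad k \geq 1,
  \end{equation*}
  are closed, convex and symmetric, and they cover $\cinfty(\R^{m+n})$. By Baire's Theorem one of them is a neighborhood of zero. Thus, for some $k$, $\ell$ and $C$,
  \begin{equation}
    \label{eq:baire}
    |\langle \varphi f, v \rangle| \leq C \| f \|_{\CC^\ell} \sum_{j = 1}^n \| L_j v \|_{\CC^k},
    \quad \forall f, v \in \cinfty_c(B_k).
  \end{equation}
  Suppose that $h$ is a peak solution whose domain $V$ lies in the chart and in $B_k$. Choose $\chi \in \cinfty_c(V)$ equal to $1$ near the peak set, so that $\Re h \leq -c < 0$ on $\supp \dd \chi$. Take $v = \chi e^{\lambda h}$ and $f = \overline{\varphi J v}$, with $\lambda \to +\infty$. The right-hand side of~\eqref{eq:baire} is $O(\lambda^{k + \ell} e^{-c \lambda})$. The left-hand side is at least
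  \begin{equation*}
    e^{-c \lambda / 2} \int_{\{ \Re h > -c/4 \}} |\varphi J \chi|^2 \, \dd x \, \dd t,
  \end{equation*}
  and this integral is positive. The contradiction proves (1).
\end{proof}

\section{Propagation of singularities}
\label{sec:propagation}

We use the local H\"older--Zygmund classes $\CC^s_*$, $s \in \R$; see~\cite[Chapter~13, Section~8]{taylor}. For positive non-integer $s$ they are the usual H\"older classes. A properly supported classical pseudodifferential operator of order $l$ maps $\CC^s_*$ into $\CC^{s - l}_*$. The local Sobolev spaces satisfy
\begin{equation}
  \label{eq:embedding}
  \sob^{s + (m + n)/2} \subset \CC^s_* \subset \sob^{s - \epsilon},
  \quad \epsilon > 0.
\end{equation}
The \emph{regularity function} of a distribution section $u$ of a vector bundle is
\begin{equation*}
  s_u(p) \dfn \sup \{ s \in \R \st u \in \CC^s_* \text{ near } p \} \in (-\infty, +\infty].
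\end{equation*}
It is lower semicontinuous. In a standard chart it can be read off from $G_\delta$.

\begin{Lem}
  \label{lem:holder}
  Let $w$ be continuous with compact support in $\R^{m+n}$. Let $s > 0$ be a non-integer, and let $\ell$ be the least integer larger than $s$.
  \begin{enumerate}
  \item If $s_w > s$ on a compact set $K$ and $|\alpha| > s$, then $\del_z^\alpha G_\delta w = O(\delta^{s - |\alpha|})$ on $K(\delta)$.
  \item Suppose that $L^\beta w$ is continuous for $|\beta| \leq \ell$ and that $s_{L_j w}(p) > s$ for all $j$. If $M^\alpha A_\delta w = O(\delta^{s - |\alpha|})$ in a fixed neighborhood of $p$ for each $\alpha$ of sufficiently large length, then $s_w(p) \geq s$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  (1) We may assume that $\delta$ is small. Let $(z,t) \in K(\delta)$ and $x \dfn \Re z$. Then $(x,t)$ lies in a fixed compact neighborhood of $K$ on which $s_w > s$. Consider the polynomial
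  \begin{equation*}
    Q(z') \dfn \sum_{|\beta| < s} \frac{M^\beta w(x,t)}{\beta!} (z' - Z(x,t))^\beta.
  \end{equation*}
  For $|\beta| < s$, the function $M^\beta(w - Q(Z))$ vanishes at $(x,t)$, hence so does $\del_x^\beta (w - Q(Z))$. Therefore
  \begin{equation*}
    |w(y,t) - Q(Z(y,t))| \leq C |x - y|^s
  \end{equation*}
  for $y$ near $x$, and then for all $y$, because $w$ is bounded and $\deg Q < s$. By Lemma~\ref{lem:gauss}(1) we have $\del_z^\alpha G_\delta (Q(Z)) = 0$. The claim now follows from~\eqref{eq:kernel}.

  (2) Fix a large $k$ and a small closed ball $B$ centered at $p$, and set $w_\delta \dfn \delta^{2k} \Delta^k A_\delta w$. By hypothesis, $w_\delta = O(\delta^s)$ on $B$. We claim that
  \begin{equation*}
    L^\beta M^\gamma w_\delta = \delta^{2k} M^\gamma \Delta^k A_\delta L^\beta w = O(\delta^{s - \ell})
    \quad \text{on $B$, for } |\beta| + |\gamma| \leq \ell.
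  \end{equation*}
  For $\beta = 0$ this is the hypothesis. For $0 < |\beta| < \ell$ it follows from (1), applied to $L^\beta w$ with exponent $s - |\beta|$. For $|\beta| = \ell$ the expression is $O(1)$ by~\eqref{eq:kernel}. By interpolation, $\| w_\delta \|_{\CC^{s'}(B)} = O(\delta^{s - s'})$ for $0 < s' < s$. The integral in~\eqref{eq:taylor} thus converges in $\CC^{s'}(B)$, and the other terms there are of class $\CC^\ell$.
\end{proof}

\begin{Thm}
  \label{thm:minimum}
  Let $U$ be an admissible chart, $u \in \D'(U)$ and $\sigma \in \R$. Suppose that
  \begin{equation*}
    s_u \geq \sigma
    \quad \text{and} \quad
    s_{\dd' u} > \sigma + n + 1
    \quad \text{in } U.
  \end{equation*}
  Then no holomorphic polynomial in $Z$, restricted to an open subset of $U$, peaks on the set $E \dfn \{ p \in U \st s_u(p) = \sigma \}$.
\end{Thm}
\begin{proof}
  The elliptic operator $D \dfn \Box + \kappa \Delta$ commutes with the $L_j$. Using a parametrix, we find $u' \in \D'(U)$ such that $D^l u' - u$ is smooth. Then $s_{u'} = s_u + 2l$ and $s_{\dd' u'} = s_{\dd' u} + 2l$. So we may assume that $\sigma > 0$.

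  Suppose that a restriction of $h = Q(Z)$ peaks on $E$, and let $p_0$ be a point of the peak set. Let $V$ be an open neighborhood of the peak set that is relatively compact in the domain of that restriction. Then $\Re h < 0$ on $E \cap \del V$. Thus $s_u > \sigma$ on the compact set $\del V \cap \{ \Re h \geq 0 \}$. By lower semicontinuity we can choose first a small $a > 0$, and then a small $\epsilon \in (0,1)$ with $\sigma + \epsilon \notin \Z$, such that
  \begin{equation}
    \label{eq:weights}
    \begin{aligned}
      s_u - a \Re h &> \sigma + 3 \epsilon && \text{on } \del V, \\
      s_{\dd' u} - a \Re h &> \sigma + 3 \epsilon + n + 1 && \text{on } \overline{V}.
    \end{aligned}
  \end{equation}

  Let $w \dfn \chi u$, where $\chi \in \cinfty_c(U)$ equals $1$ near $\overline{V}$. For $|\beta| < \sigma + 2$ the hypotheses make $L^\beta u$ continuous, hence $L^\beta w$ is continuous too. For $\alpha$ of large length, consider the $\CC^1$ functions
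  \begin{equation*}
    F_\delta(z,t) \dfn \delta^{|\alpha| - a Q(z)} \, \del_z^\alpha G_\delta w(z,t),
  \end{equation*}
  which are holomorphic in $z$. Given $p \in \del V$, choose a positive non-integer $s$ with
  \begin{equation*}
    \sigma + 3 \epsilon + a \Re h(p) < s < s_u(p).
  \end{equation*}
  If $K$ is a small compact neighborhood of $p$ and $\delta$ is small, then $s_w > s$ on $K$ and $a \Re Q \leq a \Re h(p) + \epsilon$ on $K(\delta)$. So $F_\delta = O(\delta^{\sigma + 2\epsilon})$ on $K(\delta)$, by Lemma~\ref{lem:holder}(1). The same reasoning applies to $L_j w$ at any point of $\overline{V}$, with the second line of~\eqref{eq:weights}. Passing to finite covers, we get, for every $\alpha$ of sufficiently large length,
  \begin{equation*}
    \max_{\del V} |F_\delta^\flat| = O(\delta^{\sigma + 2 \epsilon}),
    \quad
    \max_{\overline{V}(\delta)} |\nabla_t F_\delta| = O(\delta^{\sigma + 2 \epsilon + n + 1}).
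  \end{equation*}
  By Theorem~\ref{thm:stable}, $F_\delta^\flat = O(\delta^{\sigma + 2 \epsilon})$ throughout $V$. In the neighborhood of $p_0$ in $V$ where $a \Re h > - \epsilon$, this gives $M^\alpha A_\delta w = O(\delta^{\sigma + \epsilon - |\alpha|})$. Lemma~\ref{lem:holder}(2) then yields $s_u(p_0) \geq \sigma + \epsilon$, although $p_0 \in E$.
\end{proof}

For tubes, closed range is equivalent to a weak form of hypoellipticity~\cite[Theorems~2.2 and~4.4]{afjr}. Together with Theorem~\ref{thm:main}, the next result is a local statement of the same kind for all locally integrable structures. For hyperfunctions, the link between solvability and the absence of solutions with compact singular support is due to Cordaro and Tr\'epreau~\cite{ctr98}.

\begin{Cor}
  \label{cor:hypo}
  Condition~\PP\ holds at $p$ if and only if $p$ has an open neighborhood $U$ such that
  \begin{equation*}
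    \forall u \in \mathscr{E}'(U), \ \dd' u \in \cinfty(U; \Lambda^1) \Longrightarrow u \in \cinfty(U).
  \end{equation*}
\end{Cor}
\begin{proof}
  Let $U$ be admissible and let $u \in \mathscr{E}'(U)$ with $\dd' u$ smooth. If $u$ is not smooth, then $s_u$ attains a finite minimum on a compact set. The zero polynomial peaks on that set, contradicting Theorem~\ref{thm:minimum}.

  Conversely, let $h$ be a peak solution whose domain $V \subset U$ lies in a standard chart. We may assume that $V$ is connected and, adding an imaginary constant, that $h$ has a zero. Note that $h \not\equiv 0$, as $V$ is not compact. As $k \to \infty$, the solutions $(e^{-2 \pi k} - h)^i$, defined with the principal branch, converge boundedly to a distribution solution $w$. On $\{ h \neq 0 \}$ it equals $(-h)^i$ and is smooth. It has no limit along a path in this set that ends at a zero of $h$. If $\chi \in \cinfty_c(V)$ equals $1$ near the peak set, then $\dd'(\chi w)$ is smooth but $\chi w$ is not.
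\end{proof}

\section{Global solvability and finiteness theorems}
\label{sec:finiteness}

For a real covector $\theta \in T'_p$, the \emph{Levi form} is the Hermitian form on $\VV_p$ given by
\begin{equation*}
  \mathcal{L}_\theta(L_p) \dfn \frac{1}{2i} \, \theta([L, \bar{L}]_p),
\end{equation*}
where $L$ is a section of $\VV$. Let $\Omega_0$ be the open set of points $p$ such that $\mathcal{L}_\theta$ has eigenvalues of both signs for every non-zero real $\theta \in T'_p$. It includes the elliptic points, where there is no such $\theta$, and it may be empty. At each non-zero covector over $\Omega_0$, some section of $\VV$ is either elliptic or subelliptic with loss of half a derivative~\cite[Section~27.1]{hor}. By~\eqref{eq:embedding}, every distribution $u$ therefore satisfies
\begin{equation}
  \label{eq:subelliptic}
  s_u \geq s_{\dd' u} - (m + n)/2
  \quad \text{on } \Omega_0.
\end{equation}

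\begin{Def}
  A closed set $S \subset \Omega$ is \emph{nontrapping} if for every non-empty compact set $E \subset S$ there are an admissible chart $U$ and a holomorphic polynomial in $Z$ whose restriction to some open subset of $U$ peaks on $E$.
\end{Def}

For instance, a compact subset of an admissible chart is nontrapping, and so is a totally disconnected closed set at whose points~\PP\ holds: in both cases the zero polynomial will do. Further examples are given in Section~\ref{sec:cr}.

Let $\LL$ be the transpose of $\dd' : \cinfty(\Omega; \Lambda^{n-1}) \to \cinfty(\Omega; \Lambda^n)$. In a standard chart, with the trivializations given by~\eqref{eq:pairing}, we have $\LL v = -(L_1 v, \ldots, L_n v)$. Hence Theorem~\ref{thm:minimum} and~\eqref{eq:subelliptic} apply to $\LL$ as well. For a compact set $K$, let $\mathscr{E}'_K$ be the space of continuous linear functionals on $\cinfty(\Omega; \Lambda^n)$ with support in $K$, and let $N(K) \dfn \{ v \in \mathscr{E}'_K \st \LL v = 0 \}$.

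We will use the following criterion~\cite[Theorem~26.1]{mv}: \emph{a continuous linear map $T : \mathcal{X} \to \mathcal{Y}$ between Fr\'echet spaces is onto if every subset of $\mathcal{Y}'$ whose image under the transpose of $T$ is bounded is itself bounded.} The passage from regularity to existence is modeled on~\cite[Section~26.1]{hor}.

\begin{Thm}
  \label{thm:semiglobal}
  Let $K \subset \Omega$ be a compact set such that $K \setminus \Omega_0$ is nontrapping, and let $d \dfn m + 2n + 2$.
  \begin{enumerate}
  \item If $s \in \R$, $v \in \mathscr{E}'_K$ and $\LL v \in \sob^s$, then $v \in \sob^{s - d}$.
  \item The space $N(K)$ is finite dimensional and its elements are smooth.
  \item If $f \in \cinfty(\Omega; \Lambda^n)$ is annihilated by $N(K)$, there is $u \in \cinfty(\Omega; \Lambda^{n - 1})$ such that $\dd' u - f$ vanishes to infinite order on $K$.
  \end{enumerate}
\end{Thm}
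\begin{proof}
  (1) By~\eqref{eq:embedding}, $s_{\LL v} \geq s - (m + n)/2$. Suppose that $\sigma \dfn \min s_v$ is smaller than $s - d + 1$. Then $E \dfn \{ s_v = \sigma \}$ is a non-empty compact subset of $K$, which does not meet $\Omega_0$ by~\eqref{eq:subelliptic}. Since $s_{\LL v} > \sigma + n + 1$, the nontrapping hypothesis contradicts Theorem~\ref{thm:minimum}. Hence $s_v \geq s - d + 1$ everywhere, and $v \in \sob^{s - d}$.

  (2) Smoothness follows from (1). By (1) and the Closed Graph Theorem,
  \begin{equation}
    \label{eq:closed_graph}
    \| v \|_{\sob^{s - d}} \leq C_s \big( \| \LL v \|_{\sob^s} + \| v \|_{\sob^{s - d - 1}} \big)
  \end{equation}
  for all $v \in \mathscr{E}'_K$ with $\LL v \in \sob^s$. By Rellich's Lemma, $N(K)$ is finite dimensional.

  (3) Choose $f_1, \ldots, f_b \in \cinfty(\Omega; \Lambda^n)$ that induce a basis of the dual of $N(K)$. For the same $v$ as above we have
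  \begin{equation}
    \label{eq:fredholm}
    \| v \|_{\sob^{s - d}} \leq C'_s \Big( \| \LL v \|_{\sob^s} + \sum_{l = 1}^b |v(f_l)| \Big).
  \end{equation}
  Otherwise there would be a sequence of norm $1$ in $\sob^{s - d}$ along which the expression in parentheses tends to zero. A subsequence would converge in $\sob^{s - d - 1}$ to an element of $N(K)$ annihilating all the $f_l$, that is, to zero. This contradicts~\eqref{eq:closed_graph}.

  Let $\mathcal{Y}$ be the quotient of $\cinfty(\Omega; \Lambda^n)$ by the sections that vanish to infinite order on $K$. Its dual is $\mathscr{E}'_K$~\cite[Theorem~2.3.3]{hor}. A bounded set of compactly supported distributions is bounded in some $\sob^s$. Hence, by~\eqref{eq:fredholm} and the criterion above, the map
  \begin{equation*}
    (u,c) \in \cinfty(\Omega; \Lambda^{n - 1}) \times \C^b
    \longmapsto
    \Big[ \dd' u + \sum_{l = 1}^b c_l f_l \Big] \in \mathcal{Y}
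  \end{equation*}
  is onto. If it sends $(u,c)$ to $[f]$ and $f$ is annihilated by $N(K)$, then $c = 0$.
\end{proof}

\begin{Cor}
  \label{cor:compact}
  \hfill
  \begin{enumerate}
  \item If $H^n_{\dd'}(\cinfty(\Omega))$ is finite dimensional, then~\PP\ holds at every point.
  \item Suppose that $\Omega$ is compact and $\Omega \setminus \Omega_0$ is nontrapping. Then $H^0_{\dd'}(\cinfty(\Omega))$ and $H^n_{\dd'}(\cinfty(\Omega))$ are finite dimensional, $\dd'$ is globally hypoelliptic on functions, and $\dd' : \cinfty(\Omega; \Lambda^q) \to \cinfty(\Omega; \Lambda^{q + 1})$ has closed range for $q = 0$ and $q = n - 1$.
  \end{enumerate}
\end{Cor}
\begin{proof}
  Every germ of a smooth section of $\Lambda^n$ extends to $\Omega$, so the hypothesis of (1) implies condition (5) of Theorem~\ref{thm:main} at every point.

  For (2), take $K = \Omega$ in Theorem~\ref{thm:semiglobal}. The range of $\dd'$ in top degree is the annihilator of $N(\Omega)$, which is closed and of finite codimension. The proofs of the first two items of that theorem, and of~\eqref{eq:fredholm}, apply without change to $\dd'$ acting on functions. They give global hypoellipticity, finiteness of the kernel and, since $s$ is arbitrary, closed range for $q = 0$.
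\end{proof}

\begin{Rem}
  The nontrapping hypothesis is not necessary in Corollary~\ref{cor:compact}(2). For a real structure $\Omega$ itself is trapped, and the answer may then depend on Diophantine conditions, as in~\cite[Section~5]{afjr}.
\end{Rem}

\section{Applications to CR structures}
\label{sec:cr}

In this section $\VV$ is a locally integrable CR structure, that is, $\VV \cap \overline{\VV} = 0$. The next statement is a form of the known relation between the maximum principle and the Levi form; see~\cite{np24}. We include the short proof.

\begin{Prop}
  \label{prop:levi}
  Condition~\PP\ holds at $p$ if and only if no Levi form is definite in some neighborhood of $p$.
\end{Prop}
\begin{proof}
  We work in a standard chart. Let $h$ be a smooth solution, $\epsilon \geq 0$, and
  \begin{equation*}
    \psi \dfn \Re h + \epsilon |Z|^2,
    \quad
    \omega \dfn \dd h + 2 \epsilon \sum_{k = 1}^m \bar{Z}_k \, \dd Z_k.
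  \end{equation*}
  Then $\omega$ is a section of $T'$ and $\Re \omega = \dd \psi$. At a critical point of $\psi$ we thus have $\omega = i \theta$, with $\theta$ real and in $T'$. For a section $L$ of $\VV$ we have $\omega(L) = 0$, $\omega(\bar{L}) = 2 \bar{L} \psi$ and $\dd \omega(L, \bar{L}) = 2 \epsilon |\bar{L} Z|^2$. Cartan's formula gives, at that critical point,
  \begin{equation}
    \label{eq:hessian}
    L \bar{L} \psi = \epsilon |\bar{L} Z|^2 - \mathcal{L}_\theta(L).
  \end{equation}

  If $h$ is a peak solution and $\epsilon > 0$ is small, then $\psi$ has a local maximum in the domain of $h$. There $\mathcal{L}_\theta(L) \geq \epsilon |\bar{L} Z|^2$, by~\eqref{eq:hessian}. This is positive for $L \neq 0$, because $\bar{L} \notin \VV$. So $\mathcal{L}_\theta$ is definite.

  Conversely, suppose that $\mathcal{L}_\theta$ is definite at a point $p_1$; changing the sign of $\theta$, we may take it positive. The differential of $Z$ maps $T_{p_1} \Omega$ injectively onto a real subspace that spans $\C^m$. After a complex affine change of $Z$, we may assume that $Z = (z,w)$ vanishes at $p_1$ and that this subspace is $\C^n \times \R^{m - n}$. Then $(z, \Re w)$ are coordinates near $p_1$, $\Im w$ vanishes there to second order, and the $\del / \del \bar{z}_j$ span $\VV_{p_1}$.

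  Let $h_0$ be the linear function of $Z$ with $\dd h_0 = i \theta$ at $p_1$. By~\eqref{eq:hessian} with $\epsilon = 0$, up to third-order terms,
  \begin{equation*}
    \Re h_0 = - \mathsf{H}(z) + \Re q(z, \Re w),
  \end{equation*}
  with $\mathsf{H}$ a positive definite Hermitian form and $q$ a holomorphic quadratic form. The real part of $h_0 - q(z,w) - \sum_k w_k^2$ is then $-\mathsf{H}(z) - |\Re w|^2$ up to third-order terms. This function is a peak solution in every small neighborhood of $p_1$.
\end{proof}

Combining this with Theorem~\ref{thm:main}, we obtain:

\begin{Cor}
  \label{cor:cr_local}
  On a smooth, locally embeddable CR manifold of any codimension, the Poincar\'e Lemma holds at $p$ in top degree, for smooth forms or for currents, if and only if no Levi form is definite in some neighborhood of $p$.
\end{Cor}

For closed submanifolds of $\C^N$ the same condition decides the global problem.

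\begin{Thm}
  \label{thm:cr_global}
  Let $\Omega \subset \C^N$ be a smooth, properly embedded CR submanifold without boundary, of CR dimension $n \geq 1$. The following are equivalent:
  \begin{enumerate}
  \item No Levi form of $\Omega$ is definite;
  \item $H^n_{\dd'}(\cinfty(\Omega)) = \{0\}$;
  \item $H^n_{\dd'}(\cinfty(\Omega))$ is finite dimensional.
  \end{enumerate}
\end{Thm}
\begin{proof}
  By Corollary~\ref{cor:compact}(1) and Proposition~\ref{prop:levi}, we need only show that (1) implies (2). Assume (1), so that every point lies in an admissible chart. The coordinates $w_1, \ldots, w_N$ of $\C^N$ restrict to solutions on $\Omega$.

  First we check that $\Omega$ is nontrapping. Given a non-empty compact set $E \subset \Omega$, let $p \in E$ be a point farthest from the origin. The solution $h \dfn (w - p) \cdot \bar{p}$ satisfies $\Re h \leq - |w - p|^2/2$ on $E$. In an admissible chart around $p$, put
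  \begin{equation*}
    Q(z) \dfn \sum_{|\beta| \leq 2} \frac{M^\beta h(p)}{\beta!} (z - Z(p))^\beta.
  \end{equation*}
  All the derivatives $L^\gamma M^\beta$ of order at most $2$ of $h - Q(Z)$ vanish at $p$. Hence $Q(Z) = h + O(|w - p|^3)$, and the restriction of $Q(Z)$ to a small neighborhood of $p$ peaks on $E$.

  Thus Theorem~\ref{thm:semiglobal} applies to every compact set $K \subset \Omega$. Multiplications by $w_1, \ldots, w_N$ are commuting operators on the finite dimensional space $N(K)$. A common eigenvector would be smooth and supported at one point, so $N(K) = \{0\}$. Estimate~\eqref{eq:fredholm} becomes
  \begin{equation}
    \label{eq:injective}
    \| v \|_{\sob^{s - d}} \leq C_{s,K} \| \LL v \|_{\sob^s},
    \quad v \in \mathscr{E}'_K, \ \LL v \in \sob^s.
  \end{equation}

  Next, consider the compact sets $K_R \dfn \Omega \cap \{ |w| \leq R \}$. We claim that if $v$ has compact support and $\supp \LL v \subset K_R$, then $\supp v \subset K_R$. Take a unit vector $\zeta \in \C^N$ and $R' > R$, and set $h \dfn w \cdot \bar{\zeta} - R'$. As $\Re h < 0$ on $K_R$, we have $\LL(e^{\lambda h} v) = e^{\lambda h} \LL v \to 0$ in some $\sob^s$ when $\lambda \to + \infty$. By~\eqref{eq:injective}, $e^{\lambda h} v$ stays bounded in $\sob^{s - d}$. If $\phi$ is smooth with compact support in $\{ \Re h > 0 \}$, it follows that
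  \begin{equation*}
    v(\phi) = (e^{\lambda h} v)(e^{-\lambda h} \phi) \lra 0.
  \end{equation*}
  So $v$ vanishes on $\{ \Re h > 0 \}$. These sets cover $\Omega \setminus K_R$, which proves the claim.

  Finally, let $\mathcal{B}$ be a subset of the dual of $\cinfty(\Omega; \Lambda^n)$ such that $\LL(\mathcal{B})$ is bounded. Then $\LL(\mathcal{B})$ is supported in some $K_R$ and bounded in some $\sob^s$. By the claim, $\mathcal{B} \subset \mathscr{E}'_{K_R}$, and by~\eqref{eq:injective} it is bounded. The surjectivity criterion gives (2).
\end{proof}

\begin{Rem}
  Stein manifolds embed properly in some $\C^N$, so Theorem~\ref{thm:cr_global} holds for their closed CR submanifolds. In particular, if a CR submanifold of $\C^N$ has no definite Levi form, then the top-degree equation is solvable on its intersection with any small open ball centered at one of its points, with no shrinking.
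\end{Rem}

\end{document}
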